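# The sharp dimension estimate for holomorphic functions on Kähler threefolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a complete Kähler manifold of complex dimension $n\le 3$ with nonnegative Ricci curvature, the holomorphic functions of growth at most $d$ form a space of dimension at most $\binom{n+d}{n}$, for every integer $d\ge0$. This is the Euclidean comparison proposed by Yau, previously obtained under nonnegative bisectional or holomorphic sectional curvature. No assumption is made on the volume growth or on the tangent cones at infinity. The proof turns the curvature condition into a bound on the barycenter of a convex body, and then counts lattice points in this body.

## 1. Introduction

### 1.1. Background

Let $(M,g)$ be a connected complete noncompact Kähler manifold of complex dimension $n$, and let $r$ be the distance to a fixed point. For $d\ge0$, put
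$$\mathcal O_d(M)=\{f\in\mathcal O(M):\ |f|\le C_f(1+r)^d\}.$$
When $d$ is an integer, $\dim\mathcal O_d(\mathbb C^n)=\binom{n+d}{n}$. Yau proposed that Euclidean space should carry the largest number of functions of a given growth. He did so for holomorphic functions under nonnegative bisectional curvature, and for harmonic functions under nonnegative Ricci curvature; see [Yau93].

#### 1.1.1. Bisectional and holomorphic sectional curvature

The first question was answered by Ni [Ni04] for maximal volume growth, and by Chen–Fu–Yin–Zhu [CFYZ06] in general. Liu then weakened the hypothesis.

**Theorem 1.1** ([Liu16]). *If $M$ has nonnegative holomorphic sectional curvature, then $\dim\mathcal O_d(M)\le\dim\mathcal O_d(\mathbb C^n)$.*

All these proofs show that a nonzero element of $\mathcal O_d(M)$ vanishes to order at most $d$ at any point.

#### 1.1.2. Ricci curvature

Under $\operatorname{Ric}\ge0$, the spaces of harmonic functions of polynomial growth are finite dimensional by Colding–Minicozzi [CM97]. However, the Euclidean comparison for harmonic functions can fail even in integer degree [OAI26]. This leaves the holomorphic version.

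**Problem 1.2.** *If $\operatorname{Ric}\ge0$, does $\dim\mathcal O_d(M)\le\binom{n+d}{n}$ hold for every integer $d\ge0$?*

The vanishing order bound is false in this setting. For Stenzel's Calabi–Yau metric on the quadric $\{z_1^2+\dots+z_4^2=1\}$ [Ste93], the coordinates have growth $3/2$, while the equation of a tangent hyperplane vanishes to order two. The same example has $\dim\mathcal O_{3/2}\ge5>4=\dim\mathcal O_{3/2}(\mathbb C^3)$, so the degree in Problem 1.2 has to be an integer.

The closest result we know is due to H. Wang.

**Theorem 1.3** ([Wan26]). *If $\operatorname{Ric}\ge0$, then $\dim\mathcal O_d(M)\le C(n)(1+d)^n$.*

On the compact side, Lyu–Zhang [LZ26] proved the sharp bound $h^0(X,-mK_X)\le h^0(\mathbb P^n,-mK_{\mathbb P^n})$ for K-semistable Fano manifolds. They use the filtration by jets and the slope semistability of the tangent bundle.

### 1.2. Main result

**Theorem A.** *Let $M$ be a connected complete noncompact Kähler manifold of complex dimension $n\le3$ with $\operatorname{Ric}\ge0$. Then for every integer $d\ge0$,*
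$$\dim\mathcal O_d(M)\le\binom{n+d}{n}.$$

We add a few comments.

- The main case is $n=3$. The lower dimensions follow from the same estimates in a few lines.
- The theorem covers every complete Calabi–Yau threefold, including those with singular or irregular tangent cone and those of non-maximal volume growth.
- The proof uses the ring structure of holomorphic functions, which has no counterpart for harmonic functions.
- Problem 1.2 is **not** settled here for $n\ge4$, and we do not treat the case of equality.

### 1.3. Organization

- In Section 2, we bound the *sum* of the vanishing orders of a linear system at a general point by the sum of its growth orders. The jet filtration plays the same role as in [LZ26]. The analytic input is a logarithmic derivative estimate in the manner of Ahlfors' theory of associated curves [Ahl41].
- In Section 3, we attach to a linear system its Newton–Okounkov body [KK12, LM09], taken at a general point in general coordinates. The Borel invariance of such bodies was studied by Fulger–Lozovanu [FL]. We obtain a barycenter inequality analogous to the one behind Fujita's volume bound [Fuj18].
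- In Section 4, we prove the sharp estimate when this body is not too thin, using the tensor product theorem of Faltings–Wüstholz.
- In Section 5, we bound the number of lattice points by the volumes of coordinate faces, and these volumes by the barycenter. For related lattice point inequalities, see [BH16].
- In Section 6, we prove Theorem A.

### 1.4. Further discussions

Sections 2–4 and Lemma 5.1 hold in every dimension. The restriction on $n$ comes from the final count. The upper bound supplied by Section 5 can exceed $\binom{n+d}{n}$ by a term of order $d^{n-2}$. For $n=3$, Section 4 brings this excess below one, and we conclude because dimensions are integers. For $n\ge4$, a finer count would be needed.

## 2. Vanishing orders at a general point

From now on, $M$ is connected, complete and Kähler with $\operatorname{Ric}\ge0$. We write $\Delta_g=g^{i\bar j}\partial_i\partial_{\bar j}$, and $T^*$ for the holomorphic cotangent bundle.

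### 2.1. The jet filtration

Let $V\subset\mathcal O(M)$ have finite dimension $N\geq1$. For $x\in M$, set
$$F_k(x)=\{f\in V:\operatorname{ord}_xf\ge k\}.$$
Outside a proper analytic subset, the $F_k$ are holomorphic subbundles of the trivial bundle with fiber $V$. We denote this open set by $M^\circ$ and call its points *general for $V$*. Put $G_k=F_k/F_{k+1}$ and $r_k=\operatorname{rank}G_k$.

**Definition 2.1.** The *total order* of $V$ is $q(V)=\sum_kk\,r_k$, and its *slope* is $\mu(V)=q(V)/\dim V$.

Taking the leading Taylor term gives injections $\sigma_k:G_k\to\operatorname{Sym}^kT^*$.

Let $x\mapsto f_x$ be a local holomorphic section of $F_k$, with $k\ge1$. In coordinates,
$$f_x(z)=P_x(z-x)+O(|z-x|^{k+1}),$$
where $P_x$ is homogeneous of degree $k$. Hence $\partial f_x/\partial x_i$ lies in $F_{k-1}(x)$, and its term of degree $k-1$ is $-\partial_iP_x$. The second fundamental form of $F_k$ in $V$ therefore factors through a map $\theta_k:G_k\to G_{k-1}\otimes T^*$, and
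$$(\sigma_{k-1}\otimes1)\,\theta_k(f)=-\,d\big(\sigma_k(f)\big).\tag{1}$$
Here $d$ is the differential of a polynomial on $T_xM$. In particular, for $x\in M^\circ$, the space of leading terms $\bigoplus_k\sigma_k(G_k(x))$ is stable under partial derivatives.

Put $N_k=r_0+\dots+r_k$ and $q_k=\sum_{j\le k}jr_j$. The determinants of $\sigma_0,\dots,\sigma_k$ define a section $w_k$ of
$$\Lambda^{N_k}V^*\otimes\mathcal T_k,\qquad\mathcal T_k=\bigotimes_{j\le k}\Lambda^{r_j}\operatorname{Sym}^jT^*,$$
which does not vanish on $M^\circ$.

In coordinates, the components of $w_k$ are, up to constants, the determinants $\det(\partial^\alpha f_i)$. Here $f_1,\dots,f_{N_k}\in V$, and $\alpha$ runs over a set containing $r_j$ multi-indices of length $j$ for each $j\le k$. Indeed, these matrices are block triangular in a basis adapted to the filtration. It follows that $w_k$ extends holomorphically to $M$.

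**Lemma 2.2.** *Fix a Hermitian inner product on $V$, and give the $G_k$ the induced metrics. Then $u_k=\log|w_k|^2$ is subharmonic on $M$, and on $M^\circ$ we have*
$$\Delta_gu_k\ge c\,|\theta_{k+1}|^2,\qquad u_k\le C+C'\log^+\|\sigma_0\|+\sum_{j=1}^kr_j\sum_{i=1}^j\log|\theta_i|^2 .$$
*The constants $c>0$, $C$ and $C'$ do not depend on the inner product.*

*Proof.* Let $t$ be a holomorphic covariant tensor, or a finite tuple of them. Bochner's formula and $\operatorname{Ric}\ge0$ give $\Delta_g|t|^2\ge|\nabla t|^2$, where $\nabla t$ is of type $(1,0)$. By Cauchy–Schwarz, $\log(|t|^2+\varepsilon)$ is subharmonic, and hence so is $\log|t|^2$. This applies to $w_k$.

Locally on $M^\circ$, write $w_k=\xi\otimes t$. Here $\xi$ is a holomorphic generator of the determinant of the annihilator of $F_{k+1}$, and $t$ is a holomorphic section of $\mathcal T_k$. Then $\Delta_g\log|t|^2\ge0$, while $\Delta_g\log|\xi|^2$ is the squared norm of the second fundamental form of $F_{k+1}$. This proves the first inequality.

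By (1), $\|\sigma_j\|\le C\|\sigma_{j-1}\|\,|\theta_j|$. The second inequality follows from $|w_k|\le C\prod_{j\le k}\|\sigma_j\|^{r_j}$. ∎

### 2.2. The total order and the growth

We use two standard consequences of $\operatorname{Ric}\ge0$. Let $B_R$ be the ball of radius $R$ around a point $p$.

**(a)** If $v\ge0$ is subharmonic, then
$$\sup_{B_R}v\le\frac{C(n)}{\operatorname{vol}B_{2R}}\int_{B_{2R}}v.$$
This is the mean value inequality of Li–Schoen [LS84].

**(b)** If $u$ is subharmonic and $u(p)>-\infty$, then the measure $\Delta_gu$ satisfies
$$\frac{(\Delta_gu)(B_R)}{\operatorname{vol}B_R}\le\frac{C(n)}{R^2}\Big(\sup_{B_{2R}}u-u(p)\Big).$$
Indeed, the Dirichlet Green function of $B_{2R}$ with pole $p$ is at least $c(n)R^2/\operatorname{vol}B_R$ on $B_R$, by the heat kernel lower bounds of [LY86] and [SC02, Chapter 5]. One then applies the Riesz decomposition to $\sup_{B_{2R}}u-u$.

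**Proposition 2.3.** *If $V$ has a basis $f_1,\dots,f_N$ with $f_i\in\mathcal O_{d_i}(M)$, then $q(V)\le d_1+\dots+d_N$.*

*Proof.* Fix $p\in M^\circ$. For $R\ge10$, give $V$ the inner product for which the functions $R^{-d_i}f_i$ are orthonormal, and write $u_k^R$ for the function of Lemma 2.2. With constants independent of $R$, we have
$$\|\sigma_0\|\le C\ \text{ on }B_{4R},\qquad|u_k^R-u_k^{4R}|\le C,\qquad u_k^R(p)\ge-C\log R.$$

We prove by induction on $k$ that
$$\sup_{B_R}u_k^R\le-2q_k\log R+C\log\log R.\tag{2}$$
For $k=0$, this is the bound on $\sigma_0$.

Assume (2) for all indices less than $k$. Applied at radius $4R$, it gives $u_{j-1}^R\le C\log R$ on $B_{4R}$ for $1\le j\le k$. By (b) and Lemma 2.2,
$$\frac1{\operatorname{vol}B_{2R}}\int_{B_{2R}}R^2|\theta_j|^2\le C\log R .$$
By Jensen's inequality, the average of $\log(1+R^2|\theta_j|^2)$ over $B_{2R}$ is therefore at most $C\log\log R$.

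The second inequality of Lemma 2.2 gives, almost everywhere on $B_{2R}$,
$$\big(u_k^R+2q_k\log R\big)^+\le C+C\sum_{j=1}^k\log\big(1+R^2|\theta_j|^2\big).$$
The left side is nonnegative and subharmonic, so (a) yields (2).

Now take $k$ with $N_k=N$, so that $q_k=q(V)$. Then
$$u_k^R(p)=\log|w_k(f_1\wedge\dots\wedge f_N)(p)|^2-2\sum_id_i\log R,$$
and the first term is a finite constant. Divide (2) by $\log R$ and let $R\to\infty$. ∎

In particular, $\mathcal O_0(M)=\mathbb C$.

## 3. The convex body of a linear system

Fix an integer $d\ge1$ and a finite dimensional space $V$ with $1\in V\subset\mathcal O_d(M)$. Put
$$N=\dim V,\qquad N_0=\binom{n+d}{n},\qquad\tau=\frac{nd}{n+1}.$$
Let $V^k$ be the span of the products of $k$ elements of $V$, and let $h_k=\dim V^k$. Thus $\mathbb C=V^0\subset V\subset V^2\subset\cdots$, and $V^k\subset\mathcal O_{kd}(M)$.

### 3.1. Leading exponents

Choose a point $x$ and holomorphic coordinates centered at $x$. For $f\neq0$, let $\nu(f)\in\mathbb N^n$ be the exponent of the lexicographically largest monomial in the lowest homogeneous part of $f$. Then $\nu(fg)=\nu(f)+\nu(g)$.

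For a finite dimensional space $W\subset\mathcal O(M)$, the set $\Gamma(W)=\nu(W\setminus0)$ has $\dim W$ elements. If $x$ is general for $W$, and the coordinates are changed by a general linear map, then the following hold.

1. $\sum_{\alpha\in\Gamma(W)}|\alpha|=q(W)$, where $|\alpha|=\alpha_1+\dots+\alpha_n$.
2. If $\alpha\in\Gamma(W)$ and $\alpha_j>0$, then $\alpha-e_j\in\Gamma(W)$.
3. If $\alpha\in\Gamma(W)$, $\alpha_j>0$ and $i<j$, then $\alpha-e_j+e_i\in\Gamma(W)$.

The first property is the definition of $q(W)$. The second holds because the space of leading terms is stable under derivatives. The third is Galligo's theorem that generic initial ideals are Borel-fixed [Eis95, §15.9], applied in each degree.

Only countably many spaces $W$ will occur: the $V^k$, and the spaces $W_k$ of Section 4, whose definition does not involve $x$. We choose $x$ and the coordinates so that 1–3 hold for all of them. We write $\Gamma_k=\Gamma(V^k)$ and $\Gamma=\Gamma_1$.

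**Lemma 3.1.** *If $e_n\notin\Gamma$, or if $\mu(V)\le\tau$, then $N\le N_0$.*

*Proof.* If $e_n\notin\Gamma$, then $\Gamma\subset\mathbb N^{n-1}\times\{0\}$ by property 2. Proposition 2.3 gives $q(V)\le dN$, and so
$$N\le\sum_{\alpha\in\Gamma}(d+1-|\alpha|)\le\sum_{\alpha\in\mathbb N^{n-1}}(d+1-|\alpha|)^+=N_0.$$

The mean of $|\alpha|$ over $\{\alpha\in\mathbb N^n:|\alpha|\le d\}$ is $\tau$. If $\mu(V)\le\tau$, we therefore get
$$N(d+1-\tau)\le\sum_{\alpha\in\Gamma}(d+1-|\alpha|)\le\sum_{\alpha\in\mathbb N^n}(d+1-|\alpha|)^+=N_0(d+1-\tau).\qquad∎$$

We assume from now on that $e_n\in\Gamma$, so that $0,e_1,\dots,e_n\in\Gamma$.

### 3.2. The barycenter inequality

Let $P\subset\mathbb R^n_{\ge0}$ be the closure of $\bigcup_{k\ge1}\Gamma_k/k$. Since $\Gamma_k+\Gamma_l\subset\Gamma_{k+l}$, the set $P$ is convex. It contains the standard simplex. By property 2, it is *down-closed*: if $y\in P$ and $0\le y'\le y$ coordinatewise, then $y'\in P$.

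**Proposition 3.2.** *The set $P$ is compact, $h_k\sim\operatorname{vol}(P)k^n$, and*
$$\lim_{k\to\infty}\frac{\mu(V^k)}k=\frac1{\operatorname{vol}P}\int_P|y|\,dy\le\tau.$$

*Proof.* Every interior point of $P$ is strictly dominated by some $\alpha/l$ with $\alpha\in\Gamma_l$. Moreover $\lfloor k/l\rfloor\alpha\in\Gamma_k$. By property 2, for every compact $K\subset\operatorname{int}P$ and all large $k$,
$$kK\cap\mathbb Z^n\subset\Gamma_k\subset kP.\tag{3}$$

By Proposition 2.3, the mean of $|\alpha|$ on $\Gamma_k$ is at most $kd$. At least half of its points thus satisfy $|\alpha|\le2kd$, and so $h_k=O(k^n)$. By (3), $P$ has finite volume. Being convex with nonempty interior, it is bounded. Now (3) shows that $\Gamma_k/k$ equidistributes in $P$, which gives the asymptotics of $h_k$ and the limit.

Finally, apply Proposition 2.3 to a basis of $V^k$ adapted to $V^0\subset\dots\subset V^k$:
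$$q(V^k)\le d\sum_{j=1}^kj(h_j-h_{j-1})=d\Big(kh_k-\sum_{j<k}h_j\Big)=(\tau+o(1))\,kh_k.\qquad∎$$

We will use the numbers
$$b_j=\frac{n+1}{\operatorname{vol}P}\int_Py_j\,dy,\qquad L_j=\max\{t:te_j\in P\}=\max_Py_j.$$
Proposition 3.2 says that
$$b_1+\dots+b_n\le nd.\tag{4}$$

## 4. A semistability criterion

### 4.1. Slopes of linear systems

Let $\mathbb K$ be the field of germs of meromorphic functions at some point of $M$, with fixed local coordinates. For a finite dimensional space $W\subset\mathcal O(M)$, define
$$F^k(W\otimes_{\mathbb C}\mathbb K)=\Big\{\sum_if_i\otimes c_i:\ \sum_ic_i\,\partial^\alpha f_i=0\ \text{ for all }|\alpha|<k\Big\}.$$
This makes $W$ a filtered vector space over the extension $\mathbb K/\mathbb C$, of degree $q(W)$. On a complex subspace $W'\subset W$, the induced filtration is the one defined by $W'$ itself. Quotients therefore have slope
$$\mu(W/W')=\frac{q(W)-q(W')}{\dim W-\dim W'}.$$

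Such a space is *semistable* if no nonzero complex subspace has larger slope. Every filtered space has a Harder–Narasimhan filtration. We write $\mu_{\min}(W)$ for its last slope, which is also the least slope of a nonzero quotient. We refer to [DOR10, Chapter I] for this formalism and for the following theorem.

**Theorem 4.1** (Faltings–Wüstholz [FW94], Totaro [Tot96]). *For an extension of fields of characteristic zero, the tensor product of two semistable filtered vector spaces is semistable. Consequently, $\mu_{\min}(W\otimes W')=\mu_{\min}(W)+\mu_{\min}(W')$.*

By the Leibniz rule, the surjective multiplication map $W\otimes W'\to WW'$ respects the filtrations. Hence
$$\mu_{\min}(WW')\ge\mu_{\min}(W)+\mu_{\min}(W').\tag{5}$$

Put $m_k=\mu_{\min}(V^k)$. Let $W_k\subsetneq V^k$ be the last proper term of the Harder–Narasimhan filtration, possibly zero. Thus $V^k/W_k$ is semistable of slope $m_k$.

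### 4.2. The criterion

**Proposition 4.2.** *If $L_n>\tau$, then $\mu(V)\le\tau$, and hence $N\le N_0$.*

*Proof.* By (5), the sequence $m_k$ is superadditive. Since $m_k\le\mu(V^k)$, Proposition 3.2 gives
$$\lambda:=\lim_k\frac{m_k}k=\sup_k\frac{m_k}k\le\tau.$$

Suppose that $\mu(V)>\tau$. The first term $U$ of the Harder–Narasimhan filtration of $V$ is then semistable of slope $m>\tau\ge\lambda$. Fix $s\in(0,1)$, and let $j=\lfloor sk\rfloor$. For large $k$, (5) gives
$$\mu_{\min}(U^jV^{k-j})\ge jm+m_{k-j}=k\big(sm+(1-s)\lambda+o(1)\big)>k\lambda\ge m_k.$$
The map $U^jV^{k-j}\to V^k/W_k$ is therefore zero. Since $\mathcal O(M)$ is a domain, it follows that $\dim W_k\ge h_{k-j}$. The set $A_k=\Gamma_k\setminus\Gamma(W_k)$ thus satisfies
$$\#A_k\le h_k-h_{k-j}\le(ns+o(1))\operatorname{vol}(P)\,k^n.\tag{6}$$

We now bound $\#A_k$ from below. Choose $\tau'$ with $\tau<\tau'<L_n$. There are $a,l$ with $ae_n\in\Gamma_l$ and $a/l>\tau'$. Then $\lfloor k/l\rfloor ae_n\in\Gamma_k$. By properties 2 and 3, for large $k$ the set $\Gamma_k$ contains every $\beta\in\mathbb N^n$ with $|\beta|\le k\tau'$.

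By property 1, the mean of $|\alpha|$ on $A_k$ is $m_k\le k\tau$. So some $\alpha\in A_k$ has $|\alpha|\le k\tau$. By property 2, the set $\Gamma(W_k)$ is disjoint from $\alpha+\mathbb N^n$. Hence $A_k$ contains $\alpha+\beta$ whenever $|\beta|\le k(\tau'-\tau)$, and
$$\#A_k\ge\frac{(\tau'-\tau)^n}{n!}\,k^n.$$
For $s$ small enough, this contradicts (6). The last assertion follows from Lemma 3.1. ∎

## 5. Faces and lattice points

For a nonempty set $I\subset\{1,\dots,n\}$, let $v_I$ be the $|I|$-dimensional volume of the coordinate face $P\cap\mathbb R^I$. In particular $v_{\{j\}}=L_j$.

### 5.1. Volumes of the faces

**Lemma 5.1.** *For every $I$, we have $|I|!\,v_I\le\prod_{j\in I}b_j$. Moreover,*
$$n!\operatorname{vol}(P)\le b_1\cdots b_n\,(1-\delta^{n+1}),\qquad\text{where }\delta=1-\frac{L_n}{b_n}\ge0.$$

*Proof.* After rescaling the axes, we may assume that all $b_j=1$. Put $k=|I|$, $m=n-k$ and $\ell(y)=\sum_{j\in I}y_j$. The mean of $\ell$ on $P$ is then $k/(n+1)$.

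Suppose first that $k=n$. Then
$$\frac{\operatorname{vol}P}{n+1}=\int_P(1-\ell)\le\int_{\{y\ge0,\ y_n\le L_n\}}(1-\ell)^+=\frac{1-((1-L_n)^+)^{n+1}}{(n+1)!}.$$
This proves the first assertion for $k=n$. It also proves the second, once we know that $L_n\le1$, which is the first assertion for $I=\{n\}$.

Suppose now that $k<n$. Since $P$ is down-closed, its projection to $\mathbb R^I$ is $K=P\cap\mathbb R^I$. Let $g(y)^m$ be the volume of the fiber over $y\in K$. By Brunn–Minkowski, $g$ is concave, and it is maximal at $0$. For $s\in[0,1]$, put
$$K_s=\{g\ge s\,g(0)\},\qquad\rho(s)=(k!\operatorname{vol}K_s)^{1/k}.$$
Again by Brunn–Minkowski, $\rho$ is concave.

Among subsets of $\mathbb R^k_{\ge0}$ of a given volume, the integral of $\ell$ is smallest on a sublevel set of $\ell$. Thus
$$\int_{K_s}\ell\ge\frac k{k+1}\,\frac{\rho(s)^{k+1}}{k!}.$$
Integrating against $s^{m-1}ds$, we obtain
$$\frac k{n+1}\int_0^1\rho^ks^{m-1}ds\ge\frac k{k+1}\int_0^1\rho^{k+1}s^{m-1}ds.\tag{7}$$

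Concavity gives $\rho(0)\le\rho(s)-s\rho'(s)$ almost everywhere. Multiply by $\rho^ks^{m-1}$ and integrate by parts. The boundary term at $s=1$ is nonpositive, so
$$\rho(0)\int_0^1\rho^ks^{m-1}ds\le\Big(1+\frac m{k+1}\Big)\int_0^1\rho^{k+1}s^{m-1}ds.$$
Since $1+\frac m{k+1}=\frac{n+1}{k+1}$, comparison with (7) gives $\rho(0)\le1$. ∎

### 5.2. Counting the exponents

**Lemma 5.2.** *If $n=3$, then*
$$N\le v_{123}+v_{12}+\tfrac12(v_{13}+v_{23})+L_1+\tfrac12L_2+\tfrac13L_3+1.$$
*If $n=2$, then $N\le v_{12}+L_1+\frac12L_2+1$. If $n=1$, then $N\le L_1+1$.*

*Proof.* Let $I=\{i_1<\dots<i_k\}$. On $\mathbb R^I$, use the unimodular coordinates
$$t_j(y)=y_{i_j}+\dots+y_{i_k}.$$
The positive orthant becomes $\{t_1\ge\dots\ge t_k\ge0\}$.

Suppose that $\alpha\in\Gamma$ and $\beta\in\mathbb N^I$ are supported in $I$, with $t(\beta)\le t(\alpha)$ coordinatewise. Then $\beta\in\Gamma$. Indeed, one can pass from $t(\alpha)$ to $t(\beta)$ through nonincreasing sequences by lowering one coordinate at a time, and each step is a move of type 2 or 3.

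For $\alpha\in\Gamma$ supported in $I$ with $\alpha_{i_k}>0$, consider the cell
$$C_I(\alpha)=\{y\in\mathbb R^I_{\ge0}:\ \lceil t_j(y)\rceil=t_j(\alpha)\text{ for all }j\}.$$
For fixed $I$, these cells are disjoint.

They also lie in $P$. If $y\in C_I(\alpha)$, then $t(y)$ is the average over $u\in[0,1)$ of the integer vectors $(\lfloor t_j(y)+u\rfloor)_j$. These are nonincreasing and bounded by $t(\alpha)$, so they represent points of $\Gamma\subset P$. We conclude that
$$\sum_\alpha\operatorname{vol}C_I(\alpha)\le v_I.\tag{8}$$

The volume of $C_I(\alpha)$ is $\prod1/a!$, where $a$ runs over the multiplicities of the values in the sequence $t(\alpha)$. For $n=3$, add the inequalities (8) with the coefficients in the statement. The table lists what each nonzero point contributes, with $*$ denoting a positive entry.

| $\alpha$ | sets $I$ | contribution |
|---|---|---|
| $(*,*,*)$ | $123$ | $1$ |
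| $(*,0,*)$ | $123,\ 13$ | $\frac12+\frac12$ |
| $(0,*,*)$ | $123,\ 23$ | $\frac12+\frac12$ |
| $(0,0,*)$ | $123,\ 13,\ 23,\ 3$ | $\frac16+\frac14+\frac14+\frac13$ |
| $(*,*,0)$ | $12$ | $1$ |
| $(0,*,0)$ | $12,\ 2$ | $\frac12+\frac12$ |
| $(*,0,0)$ | $1$ | $1$ |

Every contribution equals one, and the constant term accounts for the origin. The last three rows prove the case $n=2$, and the last row proves the case $n=1$. ∎

## 6. Proof of the main theorem

The case $d=0$ follows from Proposition 2.3. For $d\ge1$, it suffices to prove $N\le N_0$ for every finite dimensional $V$ with $1\in V\subset\mathcal O_d(M)$. By Lemma 3.1, we may assume that $e_n\in\Gamma$, so that the body $P$ is defined.

### 6.1. Dimensions one and two

We combine Lemmas 5.1 and 5.2 with (4). For $n=1$, we get $N\le b_1+1\le d+1$. For $n=2$, we get
$$N\le\frac{(b_1+1)(b_2+2)}2\le\frac{(2d+3)^2}8=N_0+\frac18.$$
Since $N$ is an integer, $N\le N_0$.

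### 6.2. Dimension three

Suppose that $N>N_0$, so that
$$E:=6(N-N_0)\ge6.$$
Some $\alpha\in\Gamma$ then has $|\alpha|\ge d+1$, and properties 2 and 3 give $(d+1)e_1\in\Gamma$. Together with Proposition 4.2 and Lemma 5.1, this yields
$$b_1\ge L_1\ge d+1,\qquad L_3\le\frac{3d}4,\qquad L_3\le b_3.\tag{9}$$

Lemmas 5.1 and 5.2 give
$$6N\le b_1b_2b_3(1-\delta^4)+3b_1b_2+\tfrac32b_3(b_1+b_2)+6b_1+3b_2+2L_3+6,$$
where $\delta=1-L_3/b_3$. The right side increases with $b_1$. By (4), we may therefore increase $b_1$ until $b_1+b_2+b_3=3d$, and (9) remains true.

The last inequality can be rewritten as
$$6N\le(b_1+\tfrac32)(b_2+\tfrac32)(b_3+3)+\tfrac32(b_1-b_2)-\tfrac14b_3-\tfrac34-2(b_3-L_3)-b_1b_2b_3\delta^4.$$
Put $D=d+2$, so that $6N_0=D^3-D$. Define $s$ and $e$ by
$$b_1=d+\frac{1+s}2+e,\qquad b_2=d+\frac{1+s}2-e,\qquad b_3=d-1-s.$$
The product of the three factors above is
$$(D-s)\big((D+\tfrac s2)^2-e^2\big)=D^3-\tfrac34Ds^2-\tfrac14s^3-(D-s)e^2.$$
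Hence
$$E\le\tfrac14(3D+s)(1-s^2)+3e-(D-s)e^2-2(b_3-L_3)-b_1b_2b_3\delta^4.\tag{10}$$

We have $3\le D-s=b_3+3\le3D$, and in particular $3D+s>0$. If $|s|\ge1$, then (10) gives $E\le3e-3e^2\le\frac34$, a contradiction.

Thus $|s|<1$. In this range,
$$D-s>d+1,\qquad\tfrac14s(1-s^2)<0.1,\qquad-2(b_3-L_3)\le-\tfrac d2+2+2s,$$
where the last inequality comes from (9). So (10) implies
$$E\le\frac d4+3.6-\frac{3D}4s^2+2s+3e-(d+1)e^2-b_1b_2b_3\delta^4.\tag{11}$$

**The case $1\le d\le8$.** Drop the last term of (11) and maximize in $s$ and $e$:
$$E\le\frac d4+3.6+\frac4{3(d+2)}+\frac9{4(d+1)}.$$
The right side is convex in $d$. It is less than $5.5$ at $d=1$ and less than $5.99$ at $d=8$. This contradicts $E\ge6$.

**The case $d\ge9$.** The inequality $b_1\ge d+1$ says that $e\ge(1-s)/2>0$. Therefore
$$3e-(d+1)e^2\le3e-6e^2-\frac{d-5}4(1-s)^2\le\frac38-\frac{d-5}4(1-s)^2.$$
Substituting in (11), we obtain
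$$E\le5.225-\frac{4d+1}4s^2+\frac{d-1}2s-b_1b_2b_3\delta^4.$$
The terms in $s$ have maximum $\frac{(d-1)^2}{4(4d+1)}\le\frac d{16}$. Thus
$$E\le5.975+\frac{d-12}{16}-b_1b_2b_3\delta^4.\tag{12}$$
This is a contradiction when $9\le d\le12$.

Finally, let $d\ge13$. If $e\ge2$, then (11) gives $E\le\frac d4+4+6-4(d+1)<0$. So $0<e<2$, and
$$b_1b_2\ge d^2-4,\qquad b_3\ge d-2,\qquad\delta\ge1-\frac{3d}{4(d-2)}=\frac{d-8}{4(d-2)}.$$
For $d\ge13$, we have $\frac{d-8}{d-2}\ge\frac5{11}$ and $(d-8)^3\ge75(d-12)$. It follows that
$$b_1b_2b_3\delta^4\ge\frac{(d+2)(d-8)^4}{256(d-2)^2}\ge\frac5{11}\cdot\frac{75(d-12)}{256}\ge\frac{d-12}{16}.$$
Now (12) gives $E\le5.975$, again a contradiction. Hence $N\le N_0$ in all cases, and Theorem A is proved. ∎
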